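\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cF{\mathcal{F}}
\newcommand\cA{\mathcal{A}}
\newcommand{\wh}{\widehat}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}

\begin{document}
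\title{Higher additive energies of sets in convex position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d,m\geq 2$, let $t_m(d)$ be the least exponent such that the $m$-fold additive energy of every finite set $A\subset\R^d$ in convex position is at most $|A|^{t_m(d)}$. We prove that
$$t_m(d)=2m-\frac{d+1}{d-1}$$
whenever $m$ is sufficiently large in terms of $d$. The bound has constant $1$, has no $\eps$ in the exponent, and needs no hypothesis of separation, smoothness or curvature. It follows from a sharp Hausdorff--Young inequality for the vertex set of an arbitrary polytope. It passes to discrete cubes over such sets, uniformly in the size of the alphabet, and it contains Andrews' theorem on the vertices of lattice polytopes.
\end{abstract}

\maketitle

\section{Introduction}

For a finite subset $A$ of an abelian group and an integer $m\geq 2$, the $m$-fold additive energy of $A$ is
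$$E_m(A)=\#\{(a_1,\dots,a_{2m})\in A^{2m}: a_1+\dots+a_m=a_{m+1}+\dots+a_{2m}\}.$$
It never exceeds $|A|^{2m-1}$, and one would like to know how much a geometric constraint on $A$ lowers this exponent. For subsets of the cubes $\{0,\dots,L-1\}^k$, with $k$ arbitrary, the question was studied in \cite{KaneTao,DGIM,Shao}. Shao \cite{Shao} showed that for $m=2$ the saving in the exponent has order $1/\log L$. Shao and Sun \cite{ShaoSun} then found its asymptotic value for every $m$, confirming a conjecture from \cite{Shao}. In particular, the saving disappears as the alphabet grows.

In this paper we find the exact saving produced by convexity, for all large $m$. A finite set $A\subset\R^d$ is \emph{in convex position} if each of its points is a vertex of its convex hull. Let $t_m(d)$ be the least $t$ such that $E_m(A)\leq |A|^t$ for all such $A$, and put
$$\beta=\beta_d=\frac{d+1}{d-1}.$$
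The set $A=\{(y,|y|^2):y\in\{1,\dots,L\}^{d-1}\}$ has $m$-fold sumset of size $|mA|\ll_{m,d}L^{d+1}=|A|^\beta$. Since $E_m(A)\geq |A|^{2m}/|mA|$, we have
\begin{equation}\label{eq:trivial}
2m-1\geq t_m(d)\geq 2m-\beta.
\end{equation}

Upper bounds of the right order have so far been available under additional hypotheses, or in the plane. For $\delta$-separated points on a compact $C^2$ hypersurface of positive curvature, the decoupling theorem of Bourgain and Demeter \cite{BD} gives $E_m(A)\ll\delta^{-\eps}|A|^{2m-\beta}$ for $m\geq\beta$. Without separation, Mudgal \cite{Mudgal} obtained exponents $2m-3+c_m$, with $c_m>0$, on the parabola. Cushman, Demeter and Wu \cite{CDW} recently proved $E_m(A)\ll_\eps |A|^{2m-3+\eps}$ for $m\geq 3$ on every strictly convex plane curve. In higher dimensions, Jing and Wu \cite{JW} and Hu \cite{Hu} have bounded $E_2$ for subsets of algebraic varieties of bounded degree.

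Our main result is that the lower bound in \eqref{eq:trivial} is attained in every dimension.

\begin{theorem}\label{thm:main}
For every $d\geq 2$ there is $m_0(d)$ such that, for all $m\geq m_0(d)$ and every finite set $A\subset\R^d$ in convex position,
$$E_m(A)\leq |A|^{2m-\frac{d+1}{d-1}}.$$
Thus $t_m(d)=2m-\frac{d+1}{d-1}$ for $m\geq m_0(d)$.
\end{theorem}

As in \cite{DGIM,Shao,ShaoSun}, the energy bound is a case of an inequality of Hausdorff--Young type. Write $e(t)=e^{2\pi it}$. For $f:A\to\C$, let $\|f\|_q$ be its $\ell^q$ norm, and let
$$\|\wh f\|_p^p=\lim_{L\to\infty}\frac1{(2L)^d}\int_{[-L,L]^d}\Big|\sum_{a\in A}f(a)e(a\cdot z)\Big|^p\dd z.$$

\begin{theorem}\label{thm:HY}
For every $d\geq 2$ there is $p_0(d)$ with the following property. Let $p\geq p_0(d)$, and define $q$ by
\begin{equation}\label{eq:q}
\frac1q=1-\frac{\beta}{p}.
\end{equation}
If $A\subset\R^d$ is a finite set in convex position, then $\|\wh f\|_p\leq\|f\|_q$ for every $f:A\to\C$.
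\end{theorem}

Theorem \ref{thm:main} is the case $p=2m$, $f=1_A$. By H\"older's inequality we also get the discrete restriction estimate
$$\|\wh f\|_p\leq |A|^{\frac12-\frac{\beta}{p}}\|f\|_2\qquad(p\geq p_0(d)),$$
which is sharp and has no loss in $|A|$ or in the spacing of $A$. Because the constant in Theorem \ref{thm:HY} is $1$, the inequality tensorizes.

\begin{corollary}\label{cor}
Let $m\geq m_0(d)$, and let $D_1,\dots,D_k\subset\R^d$ be finite sets in convex position. Then every nonempty $A\subset D_1\times\dots\times D_k$ satisfies
$$E_m(A)\leq|A|^{2m-\beta},\qquad |mA|\geq|A|^{\beta}.$$
\end{corollary}

So for discrete cubes over convex alphabets the optimal saving is exactly $2/(d-1)$, however large the alphabet and the number of coordinates.

Corollary \ref{cor} also contains the theorem of Andrews \cite{Andrews} that a lattice polytope in $\R^d$ of volume $V>0$ has $O_d(V^{(d-1)/(d+1)})$ vertices. Indeed, if $A$ is its vertex set, then $mA$ consists of lattice points of the $m$-th dilate, so $|A|^\beta\leq|mA|\ll_d m^dV$. Theorem \ref{thm:main} can thus be viewed as a form of Andrews' theorem with no lattice.

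Our value of $m_0(d)$ is effective but large, and we do not obtain the sharp bound for small $m$; see Conjecture \ref{conj}. Section \ref{sec:outline} reduces Theorem \ref{thm:HY} to a statement about extremal functions and outlines its proof. Sections \ref{sec:extremal}, \ref{sec:tree} and \ref{sec:level} supply the three ingredients, and Section \ref{sec:proof} combines them.

\section{Proof outline}\label{sec:outline}

Given a finite set $A\subset\R^d$, let $G$ be the compact dual of a finitely generated subgroup of $\R^d$ containing $A$. Write $\meas$ for its Haar probability measure and $e_a$ for the character corresponding to $a$. The group $\R^d$ acts on $G$ by translations, with dense orbits, according to the rule
$$e_a(x+z)=e_a(x)e(a\cdot z)\qquad(x\in G,\ z\in\R^d).$$
We regard $\wh f=\sum_a f(a)e_a$ as a function on $G$. Its $L^p(G)$ norm is the quantity $\|\wh f\|_p$ defined above, and this is unchanged when an invertible affine map is applied to $A$.

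Throughout, $n=d-1$, so that $\beta=1+2/n\leq 3$. The exponent $q$ is given by \eqref{eq:q}, and $p$ is large enough that $1<q\leq 2$. Constants $C,c>0$ and implied constants depend only on $d$, unless a subscript indicates further dependence. They never depend on $A$ or $p$.

Call a nonzero $f:A\to\C$ \emph{extremal} if it maximizes $\|\wh f\|_p/\|f\|_q$. Extremal functions exist by compactness. The maximum is at least $1$, which is the value at a point mass.

\begin{proposition}\label{prop:main}
Let $d\geq 2$, let $p$ be sufficiently large in terms of $d$, and let $A\subset\R^d$ be a finite set in convex position. Then every extremal function on $A$ is supported on a hyperplane.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:HY} and Corollary \ref{cor}]
Let $f$ be extremal. Its support lies in a hyperplane and is in convex position there. If $d=2$, the support has at most two points, and Lemma \ref{lem:two} below shows that $f$ is a point mass. If $d\geq 3$, induction on $d$ gives $\|\wh f\|_p\leq\|f\|_{\tilde q}$, where $1/\tilde q=1-\beta_{d-1}/p$. Since $\tilde q>q$, we have $\|f\|_{\tilde q}\leq\|f\|_q$. This proves the theorem.

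For a function on $D_1\times\dots\times D_k$, apply the theorem in the first variable, exchange the $L^p$ and $\ell^q$ norms by Minkowski's inequality (valid since $q\leq p$), and induct on $k$. This is the tensorization argument of \cite{DGIM}. Taking $p=2m$ and $f=1_A$ gives the energy bound, and Cauchy--Schwarz gives the bound for $|mA|$.
\end{proof}

\subsection{Comparing an extremal function with one of its pieces}

Suppose that $f$ is extremal and is not supported on a hyperplane. Normalize so that $\|\wh f\|_p=1$, and let $\mu$ be the probability measure proportional to $|f|^q$. If $F_Q$ is the part of $\wh f$ coming from a piece $Q$ of $A$, then extremality says that
$$\|F_Q/\mu(Q)\|_p^p\leq\mu(Q)^{-\beta}.$$
We will contradict this for a suitable piece.

In Section \ref{sec:extremal} we show that, after an affine change of variables, the peaks of $|\wh f|^p$ have volume $O(p^{-d/2})$. This is the Gaussian factor behind the Babenko--Beckner constant in \cite{Shao,ShaoSun}.

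In Section \ref{sec:tree} a Calder\'on--Zygmund stopping time with a large parameter $R$ cuts a fixed proportion of $\mu$ into pieces $Q$. Each lies in a plank $\Delta_Q$ of volume at most $2R^{-1/n}\mu(Q)^\beta$. This is where the exponent $\beta$ enters. Comparisons between mass and volume of this kind also underlie the proof of Andrews' theorem in \cite{BL} and Oberlin's affine dimension \cite{Oberlin}.

The uncertainty principle suggests that each peak of $\wh f$ forces a peak of $F_Q/\mu(Q)$ of the same height and of volume $\gg p^{-d/2}|\Delta_Q|^{-1}$. If different peaks of $\wh f$ produce disjoint peaks of $F_Q$, then $\|F_Q/\mu(Q)\|_p^p\gg|\Delta_Q|^{-1}$, a contradiction for large $R$.

The difficulty is that the pieces occur at arbitrarily many scales, so no loss per scale is allowed. In Section \ref{sec:level} we prove a level set estimate that is uniform in the number of scales, by an adapted clustering procedure. It belongs to the circle of ideas around Wolff's inequality \cite{Wolff} and the endpoint estimates of Heo, Nazarov and Seeger \cite{HNS}. Its constant depends badly on $R$, but this does not matter once $p$ is large in terms of $R$. In Section \ref{sec:proof} we use it to show that almost all pieces are in phase at almost all peaks, and we deduce the required disjointness.

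\subsection{Questions and speculations}

The example of the paraboloid suggests the following range.

\begin{conjecture}\label{conj}
For every $p>2\beta$, the inequality $\|\wh f\|_p\ll_{d,p}\|f\|_q$ holds on all finite sets in convex position in $\R^d$. In particular, $E_2(A)\ll_d|A|^{3-2/(d-1)}$ when $d\geq 4$.
\end{conjecture}

The constant cannot be $1$ in this whole range. For instance, a two-point set has $E_2=6>2^{7/3}$.

\begin{question}
What is the least admissible $m_0(d)$? Is it bounded independently of $d$?
\end{question}

\section{Extremal functions}\label{sec:extremal}

From now on $f$ is extremal on $A$, and $F=\wh f$ is normalized by $\|F\|_p=1$. Put $\mu(a)=|f(a)|^q/\|f\|_q^q$. For $S\subset A$ write $F_S=\wh{1_Sf}$. Extremality means that
\begin{equation}\label{eq:ext}
\|\wh{uf}\|_p\leq\Big(\sum_a\mu(a)|u(a)|^q\Big)^{1/q}\qquad\text{for every }u:A\to\C.
\end{equation}
In particular $\|F_S\|_p\leq\mu(S)^{1/q}$. Let $\PP$ and $\E$ denote probability and expectation for the measure $|F|^p\dd x$ on $G$. Taking $u=1+s1_S$ in \eqref{eq:ext} and differentiating at $s=0$, where equality holds, gives
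\begin{equation}\label{eq:EL}
\E\Real(F_S/F)=\mu(S).
\end{equation}

Fix a sufficiently small constant $\tau\in(0,1/(2d))$. The first lemma plays the role of the analysis near a point mass in \cite[Section 4.3]{Shao}. It uses the standard uniform smoothness inequality for $L^p$ (compare \cite{RX}), whose short proof we include.

\begin{lemma}\label{lem:hyperplane}
If $p$ is large, then no hyperplane $H$ satisfies $1-\tau\leq\mu(H)<1$.
\end{lemma}

\begin{proof}
Suppose that $\mu(H)=1-t$ with $0<t\leq\tau$, and translate so that $0\in H$. Let $F_0=F_{A\cap H}$ and $F_1=F-F_0$. Then
$$\|F_0\|_p\leq\alpha:=(1-t)^{1/q},\qquad\|F_1\|_p\leq\gamma:=t^{1/q}.$$
Along the lines normal to $H$, the function $F_0$ is constant and $F_1$ has mean zero. Hence $\int|F_0|^{p-2}\overline{F_0}F_1=0$, so the function $\varphi(s)=\|F_0+sF_1\|_p^2$ has $\varphi'(0)=0$. Differentiating twice and applying H\"older's inequality gives
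$$\varphi''(s)\leq 2(p-1)\|F_0+sF_1\|_p^{2-p}\int|F_0+sF_1|^{p-2}|F_1|^2\leq 2(p-1)\gamma^2.$$
Since $\alpha\geq1/2$, it follows that for $0\leq s\leq 1$,
$$1\leq\|F_0+sF_1\|_p+(1-s)\gamma\leq\alpha+ps^2\gamma^2+(1-s)\gamma.$$

If $\gamma\leq 1/(2p)$, take $s=1$. Then
$$\frac tq\leq 1-\alpha\leq p\gamma^2=pt\gamma^{2-q}\leq\frac t2(2p)^{q-1}.$$
This is false for large $p$, because $q=1+O(1/p)$.

Otherwise take $s=1/(2p\gamma)$, which gives $\alpha+\gamma\geq 1+1/(4p)$. For $0<u<1$ we have $u^{1/q}-u\leq\frac3p u^{1/2}\log(1/u)$. Therefore
$$\alpha+\gamma-1\leq\frac3p\Big(t^{1/2}\log\frac1t+\log\frac1{1-t}\Big)<\frac1{4p}$$
if $\tau$ is small enough. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:two}
If $d=2$ and $p$ is large, then the support of $f$ does not consist of exactly two points.
\end{lemma}

\begin{proof}
Suppose that the support is $\{a,b\}$. By Lemma \ref{lem:hyperplane} both points have mass greater than $\tau$, so $|f(a)|\asymp|f(b)|$. Thus
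$$\|\wh f\|_p^p=\int_0^1\big||f(a)|+|f(b)|e(\theta)\big|^p\dd\theta\ll p^{-1/2}\|f\|_1^p\leq 8p^{-1/2}\|f\|_q^p.$$
For large $p$ this makes $f$ worse than a point mass.
\end{proof}

\emph{For the rest of the paper we assume, for a contradiction, that $f$ is not supported on a hyperplane.} By Lemma \ref{lem:hyperplane}, every hyperplane then has mass less than $1-\tau$.

\begin{lemma}\label{lem:frame}
After an invertible affine change of variables, the following hold.
\begin{enumerate}
\item[(i)] $\mu([0,1/2]^d)\geq 1/2$.
\item[(ii)] For every hyperplane $H$, the points at distance at least $c$ from $H$ have mass at least $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a linear form $\zeta$, let $\omega(\zeta)$ be the least length of a closed interval $I$ with $\mu(\zeta^{-1}(I))\geq1-\tau$. The function $\omega$ is continuous, homogeneous, and positive away from $0$.

Among $d$-tuples of forms with $\omega(\zeta_i)\leq 1/2$, choose one maximizing $|\det(\zeta_1,\dots,\zeta_d)|$, and use these forms as coordinates. Some translate of $[0,1/2]^d$ has mass at least $1-d\tau$, which gives (i). Maximality implies that $\omega(\sum t_i\zeta_i)\geq\frac12\max|t_i|$, which gives (ii).
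\end{proof}

We keep these coordinates. For a function $u$ on $G$, let $\cA u(x)$ be the average of $u(x+z)$ over the Euclidean ball $|z|\leq1$.

\begin{lemma}[Peaks are narrow]\label{lem:peaks}
For every measurable $\Omega\subset G$, with $p'=p/(p-1)$,
$$\big\|\cA(1_\Omega|F|^{p-1})\big\|_{p'}\leq\PP(\Omega)^{1-2/p}\,(Cp^{-d/2})^{1/p}.$$
\end{lemma}

\begin{proof}
By H\"older's inequality,
$$\cA(1_\Omega|F|^{p-1})\leq\cA(1_\Omega|F|^p)^{1-2/p}\,\cA(|F|^{p/2})^{2/p}.$$
After a second application of H\"older's inequality, it suffices to prove that $\|\cA(|F|^{p/2})\|_2^2\ll p^{-d/2}$. This will follow from
\begin{equation}\label{eq:J}
\int_{|z|\leq2}J(z)\dd z\ll p^{-d/2},\qquad J(z):=\int_G|F(x)F(x+z)|^{p/2}\dd x.
\end{equation}

Write $\langle t\rangle$ for the distance from $t$ to $\Z$. Apply \eqref{eq:ext} with $u(a)=\frac12(1+e(a\cdot z-\theta))$, noting that $|u(a)|^q\leq1-c\langle a\cdot z-\theta\rangle^2$. We obtain
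$$\int_G\Big|\frac{F(x)+e(-\theta)F(x+z)}2\Big|^p\dd x\leq\exp\Big(-cp\sum_a\mu(a)\langle a\cdot z-\theta\rangle^2\Big).$$
For $r,r'\geq0$ we have $|r+r'e(\theta)|\geq2\sqrt{rr'}\,|\cos\pi\theta|$. Hence the integral of the left side over $\theta\in[0,1]$ is $\gg p^{-1/2}J(z)$.

Now choose random points $a_0,\dots,a_d$ as follows. The point $a_0$ has law $\mu$. Given $a_0,\dots,a_{i-1}$, choose a hyperplane containing them, and sample $a_i$ from $\mu$ conditioned to lie at distance at least $c$ from it. By Lemma \ref{lem:frame}(ii), the law of each $a_i$ is at most $\mu/\tau$. By Jensen's inequality, the integral in \eqref{eq:J} is therefore bounded by a constant times the expectation of
$$p^{1/2}\int_{|z|\leq2}\int_0^1\exp\Big(-cp\langle a_0\cdot z-\theta\rangle^2-cp\sum_{i=1}^d\langle(a_i-a_0)\cdot z\rangle^2\Big)\dd\theta\dd z.$$
The integral in $\theta$ contributes $O(p^{-1/2})$. In the orthonormal coordinates obtained by applying Gram--Schmidt to the vectors $a_i-a_0$, the form $(a_i-a_0)\cdot z$ equals $r_iz_i$ plus a function of $z_1,\dots,z_{i-1}$, where $|r_i|\geq c$. Integrating over $z_d,\dots,z_1\in[-2,2]$ in turn contributes $O(p^{-1/2})$ each time. This proves \eqref{eq:J}.
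\end{proof}

\section{Decomposing the convex surface}\label{sec:tree}

\subsection{The stopping time}

Write points of $\R^d$ as $a=(a',a_d)$ with $a'\in\R^n$. Choose a supporting hyperplane of $A$ at each of its points. Sort the points of $A\cap[0,1/2]^d$ according to the position and sign of the largest coordinate of the normal. After permuting and reflecting coordinates, we obtain a set $A_0\subset A\cap[0,1/2]^d$ with $\mu(A_0)\geq1/(4d)$ whose supporting hyperplanes are graphs of affine functions with slope $O(1)$ lying below $A$. The maximum $\phi:\R^n\to\R$ of these functions is convex and $O(1)$-Lipschitz, and $A_0$ lies on its graph.

For a dyadic cube $P\subset P_0:=[0,1)^n$ of side $\ell(P)$ and volume $|P|$, put
$$\mu(P)=\mu\{a\in A_0:a'\in P\},\qquad\dens(P)=\frac{\mu(P)}{|P|},\qquad h(P)=\min_{L\text{ affine}}\sup_P|\phi-L|.$$
Let $L_P$ be a minimizing affine function, and let $\xi_P$ be its gradient.

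Let $R$ be sufficiently large in terms of $d$. Call $P$ \emph{regular} if
$$R^{-1}\leq\dens(P)\leq R\qquad\text{and}\qquad R^{-4}\leq\frac{h(P)}{\ell(P)^2}\leq R^{1+1/n}.$$
Starting from $P_0$, subdivide each regular cube into its $2^n$ children, and stop at cubes that are not regular. The cubes that occur form the \emph{tree}, and those at which we stop are its \emph{leaves}. The tree is finite because $\mu$ has finite support, and the leaves partition $P_0$.

For $P$ in the tree, define $\bar h(P)=\max(h(P),R^{-4}\ell(P)^2)$ and the plank
$$\Delta_P=\{(y,t):y\in P,\ |t-L_P(y)|\leq\bar h(P)\}.$$
It contains the graph of $\phi$ over $P$. Every cube of the tree other than $P_0$ has a regular parent, so throughout the tree
\begin{equation}\label{eq:tree}
\dens(P)\leq2^nR,\qquad\bar h(P)\asymp_R\ell(P)^2.
\end{equation}

Let $\cQ$ be the set of leaves $Q$ with $\dens(Q)\geq R^{-1}$ and $h(Q)\leq R^{1+1/n}\ell(Q)^2$.

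\begin{lemma}\label{lem:leaves}
We have $\sum_{Q\in\cQ}\mu(Q)\geq1/(5d)$, and every $Q\in\cQ$ satisfies
$$|\Delta_Q|\leq2R^{-1/n}\mu(Q)^\beta.$$
\end{lemma}

\begin{proof}
Since $n\beta=n+2$,
$$\frac{|\Delta_Q|}{\mu(Q)^\beta}=\frac{2\bar h(Q)}{\ell(Q)^2}\dens(Q)^{-\beta}.$$
A leaf in $\cQ$ has either $\dens(Q)>R$ or $\bar h(Q)=R^{-4}\ell(Q)^2$. The ratio is at most $2R^{1+1/n-\beta}=2R^{-1/n}$ in the first case, and at most $2R^{\beta-4}\leq2R^{-1}$ in the second.

The leaves of density less than $R^{-1}$ have total mass at most $R^{-1}$. To treat the other excluded leaves, let $\nu$ be the distributional Laplacian of $\phi$, restricted to a sufficiently large fixed ball. It is a positive measure of mass $O(1)$. Let $\mathcal M\nu$ be its Hardy--Littlewood maximal function.

Given $y\in P$, subtract from $\phi$ a supporting affine function at $y$. The resulting convex function is nonnegative, and its average over the sphere of radius $r\leq2\sqrt n$ about $y$ equals
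$$c_n\int_0^rs^{1-n}\nu(B(y,s))\dd s\ll r^2\mathcal M\nu(y).$$
By the sub-mean value inequality, its supremum on $B(y,r/2)$ obeys the same bound. Thus $h(P)\ll\ell(P)^2\mathcal M\nu(y)$ for every $y\in P$. By the weak type $(1,1)$ inequality, the leaves with $h(Q)>R^{1+1/n}\ell(Q)^2$ have total volume $O(R^{-1-1/n})$. By \eqref{eq:tree} their mass is $O(R^{-1/n})$, and the lemma follows.
\end{proof}

\subsection{Norms and sublevel sets}

For $P$ in the tree and $z=(z',z_d)\in\R^d$, define
$$\|z\|_P=\ell(P)|z'+z_d\xi_P|+\bar h(P)|z_d|.$$
This norm is dual to the plank: its unit ball has volume $\asymp|\Delta_P|^{-1}$, and $|z\cdot(a-b)|\ll\|z\|_P$ for $a,b\in\Delta_P$. Also $\|z\|_{P_0}\asymp_R|z|$.

If $P'$ is a child of $P$, then $|L_P-L_{P'}|\leq2h(P)$ on $P'$, so $|\xi_P-\xi_{P'}|\ll_R\ell(P)$. Summing a geometric series, the last bound holds for every descendant $P'$ of $P$ in the tree. Consequently, if $P'$ lies $j$ levels below $P$, then
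\begin{equation}\label{eq:compare}
4^{-j}\|z\|_P\ll_R\|z\|_{P'}\ll_R2^{-j}\|z\|_P.
\end{equation}

Put $\Phi_z(y)=z'\cdot y+z_d\phi(y)$. This function is convex or concave, and its oscillation satisfies
\begin{equation}\label{eq:osc}
\osc_P\Phi_z\ll\|z\|_P,\qquad\text{with}\quad\osc_P\Phi_z\asymp\|z\|_P\ \text{ if $P$ is regular}.
\end{equation}
For the lower bound, note that a regular cube has $\bar h(P)=h(P)$. The definition of $h(P)$ gives $|z_d|h(P)\leq\osc_P\Phi_z$, and we have $\ell(P)|z'+z_d\xi_P|\leq\osc_P\Phi_z+2|z_d|h(P)$.

\begin{lemma}\label{lem:sublevel}
There is $c_R>0$ with the following property. Let $P$ be in the tree, and let $z\neq0$, $t\in\R$ and $j\geq0$. Consider the regular cubes of the tree that lie $j$ levels below $P$ and contain a point $y$ with
$$|\Phi_z(y)-t|\leq c_R4^{-j}\|z\|_P.$$
Their total volume is $O(2^{-j}|P|)$.
\end{lemma}

\begin{proof}
We may assume that $\Phi_z$ is convex. Put $\delta=c_R4^{-j}\|z\|_P$. If $c_R$ is small, then by \eqref{eq:compare} and \eqref{eq:osc} the oscillation of $\Phi_z$ on each of these cubes exceeds $4\delta$. Each cube therefore meets the boundary of one of the two convex sets $\{\Phi_z\leq t\pm2\delta\}$. The boundary of a convex set meets $O(2^{j(n-1)})$ of the dyadic cubes $j$ levels below $P$.
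\end{proof}

For a leaf $Q$, let $\sigma_Q$ be the uniform probability measure on $\Delta_Q$. For any $P$ in the tree, put
$$\sigma_P=\sum_{\text{leaves }Q\subset P}\frac{|Q|}{|P|}\sigma_Q,\qquad\wh{\sigma_P}(z)=\int e(b\cdot z)\dd\sigma_P(b).$$

\begin{lemma}\label{lem:decay}
For every $P$ in the tree and every $z\neq0$, we have $|\wh{\sigma_P}(z)|\ll_R\|z\|_P^{-1/10}$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=\|z\|_P$ is large in terms of $R$, and that $\Phi_z$ is convex. Choose $J$ with $2^J\asymp\lambda^{3/5}$. Partition $P$ into the cubes $P'$ of the tree that lie exactly $J$ levels below $P$, together with the leaves at smaller depth.

First suppose that $\|z\|_{P'}\geq\lambda^{1/10}$. If $P'$ is a leaf, then $|\wh{\sigma_{P'}}(z)|\ll\|z\|_{P'}^{-1}$ by direct computation. Otherwise $|z_d|\ell(P')^2\ll_R\lambda^{-1/5}$. The measure $\sigma_{P'}$ projects to the uniform measure on $P'$, and it lies within vertical distance $O_R(\ell(P')^2)$ of the graph of $L_{P'}$. Hence
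$$|\wh{\sigma_{P'}}(z)|\ll_R\lambda^{-1/5}+\big(\ell(P')|z'+z_d\xi_{P'}|\big)^{-1}\ll_R\lambda^{-1/10}.$$

It remains to bound the volume of the cubes with $\|z\|_{P'}<\lambda^{1/10}$. Suppose that such a cube lies $j\leq J$ levels below $P$ and has centre $y_0$. By \eqref{eq:compare} we have $2^j\gg_R\lambda^{9/20}$. For $y\in P$, the point $y_0+c2^{-j}(y_0-y)$ lies in $P'$. So convexity and \eqref{eq:osc} give
$$\Phi_z(y_0)-\inf_P\Phi_z\ll2^j\lambda^{1/10}\ll\lambda^{7/10}.$$
Choose $i$ with $2^i\asymp\lambda^{1/10}$. Then $i<j$, so the ancestor of $P'$ lying $i$ levels below $P$ is regular. Moreover $c_R4^{-i}\lambda\asymp_R\lambda^{4/5}$ exceeds the last bound. By Lemma \ref{lem:sublevel}, with $t=\inf_P\Phi_z$, these cubes have total volume $O(\lambda^{-1/10}|P|)$.
\end{proof}

\section{A level set estimate}\label{sec:level}

The essential feature of the next estimate is that it does not depend on the depth or shape of the tree.

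\begin{proposition}\label{prop:level}
For each leaf $Q$, let $a_Q\in\Delta_Q$, and let $u_Q:G\to\C$ be continuous with $|u_Q|\leq1$. Suppose that for every $x\in G$ the function
$$z\mapsto u_Q(x+z)e(-a_Q\cdot z)$$
is $1$-Lipschitz with respect to $\|\cdot\|_Q$. Put $Y_Q=\{x+z:u_Q(x)\neq0,\ \|z\|_Q\leq1\}$. Then for $0<\eta\leq1$,
$$\meas\Big\{\Big|\sum_Q|Q|u_Q\Big|\geq\eta\Big\}\ll_R\eta^{-r}\sum_Q|Q|\,|\Delta_Q|\meas(Y_Q),$$
where $r\geq 1$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $N=\lceil32\eta^{-2}\rceil$. By Lemma \ref{lem:decay} there is $\rho\geq1$, with $\rho\ll_RN^{10}$, such that
\begin{equation}\label{eq:rho}
|\wh{\sigma_P}(z)|\leq\frac1{2N}\qquad\text{whenever }\|z\|_P\geq\rho.
\end{equation}
Fix $x\in G$ and a large $L$, and let
$$X=\Big\{z:|z|\leq L,\ \Big|\sum_Q|Q|u_Q(x+z)\Big|\geq\eta\Big\}.$$
Let $Z\subset X$ be a maximal $\rho$-separated set for $\|\cdot\|_{P_0}$. Then $\vol(X)\ll_R\rho^d|Z|$. There are numbers $\alpha(z)$ of modulus $1$ such that
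\begin{equation}\label{eq:dual}
\eta|Z|\leq\sum_Q|Q|\,\Big|\sum_{z\in Z}\alpha(z)u_Q(x+z)\Big|.
\end{equation}

\smallskip
\emph{Step 1: clustering.} To each cube $P$ of the tree we attach a partition of $Z$ into \emph{clusters}, each declared \emph{open} or \emph{closed}. Open clusters will have fewer than $N$ points, and closed clusters will have between $N$ and $2N$ points. Points in different open clusters at $P$ will be at distance at least $\rho$ in $\|\cdot\|_P$. At $P_0$ the clusters are the singletons, and all are open.

Suppose that $P$ is regular and that its clusters have been defined. Join two open clusters by an edge if they contain points at distance at most $K\rho$ in $\|\cdot\|_P$. Here $K\ll_R1$ is such that $\|\cdot\|_P\leq K\|\cdot\|_{P'}$ for every child $P'$.

As long as some connected family of open clusters has at least $N$ points in total, take a minimal such family, merge it into a closed cluster, and delete it from the graph. The new cluster has fewer than $2N$ points, since a finite connected graph has a vertex whose removal leaves it connected. When no such family remains, merge each remaining component into one open cluster. Clusters that were already closed are left unchanged.

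Attach the resulting partition to every child of $P$. It has the required properties.

\smallskip
\emph{Step 2: cancellation within clusters.} For a cluster $S$ put $T_S(b)=\sum_{z\in S}\alpha(z)e(b\cdot z)$. Let $\Pi(P)$ be the set of ordered pairs of points that are first united in the step performed at $P$. Such points lie in different open clusters at $P$, so \eqref{eq:rho} applies to their difference. Expanding the square,
$$\sum_Q|Q|\int\sum_{S\text{ at }Q}|T_S|^2\dd\sigma_Q=|Z|+\sum_{P\text{ regular}}|P|\sum_{(z,\tilde z)\in\Pi(P)}\alpha(z)\overline{\alpha(\tilde z)}\,\wh{\sigma_P}(z-\tilde z).$$
Along any branch of the tree at most $2N|Z|$ ordered pairs are ever united. Hence $\sum_P|P||\Pi(P)|\leq2N|Z|$, and the last display is at most $2|Z|$. There are at most $|Z|/N$ closed clusters at any leaf, so Cauchy--Schwarz gives
\begin{equation}\label{eq:closed}
\sum_Q|Q|\int\sum_{S\text{ closed at }Q}|T_S|\dd\sigma_Q\leq\sqrt{2/N}\,|Z|\leq\frac\eta4|Z|.
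\end{equation}

\smallskip
\emph{Step 3: comparison with \eqref{eq:dual}.} Choose $j$ so that $2^j$ is comparable to $N\rho/\eta$ times a sufficiently large constant depending on $R$. For a leaf $Q$, let $Q^*$ be its ancestor $j$ levels up, or $P_0$ if there is no such ancestor. Split the inner sum in \eqref{eq:dual} according to the clusters at $Q^*$.

Let $S$ be closed at $Q^*$. Then $Q^*\neq P_0$, and $S$ is also a closed cluster at $Q$. Any two points of $S$ are connected by at most $2N$ steps, each of length at most $K\rho$ in the norm of some ancestor of $Q^*$. By \eqref{eq:compare}, the diameter of $S$ in $\|\cdot\|_Q$ is $O_R(N\rho2^{-j})$. For every $b\in\Delta_Q$, the function $z\mapsto u_Q(x+z)e(-b\cdot z)$ is $O(1)$-Lipschitz in that norm. By the choice of $j$,
$$\Big|\sum_{z\in S}\alpha(z)u_Q(x+z)\Big|\leq|T_S(b)|+\frac\eta4|S|.$$
Average over $b$ and use \eqref{eq:closed}. The closed clusters contribute at most $\eta|Z|/2$ to \eqref{eq:dual}.

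Different open clusters at $Q^*$ are at distance $\gg_R4^{-j}$ in $\|\cdot\|_Q$, by \eqref{eq:compare}. Choose a point with $u_Q(x+z)\neq0$ from each open cluster that has one. Packing disjoint $\|\cdot\|_Q$-balls around these points shows that their number is
$$\ll_R4^{jd}|\Delta_Q|\vol\{z:|z|\leq L+L_0,\ x+z\in Y_Q\},$$
where $L_0$ is independent of $x$ and $L$. Each such cluster contributes at most $N$ to the inner sum in \eqref{eq:dual}. We conclude that
$$\vol(X)\ll_R\rho^d\eta^{-1}N4^{jd}\sum_Q|Q|\,|\Delta_Q|\vol\{z:|z|\leq L+L_0,\ x+z\in Y_Q\}.$$
The factor before the sum is $O_R(\eta^{-r})$. Now integrate over $x\in G$, divide by the volume of the ball of radius $L$, and let $L\to\infty$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

The parameters are chosen in the following order: $R$ is large in terms of $d$, an integer $k$ is large in terms of $R$, and $p$ is large in terms of both. Put
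$$\eps=p^{-3/4},\qquad s=p^{-1/20}.$$
For $Q\in\cQ$, let $A_Q=\{a\in A_0:a'\in Q\}$, fix a point $a_Q\in A_Q$, and set $g_Q=F_{A_Q}/\mu(Q)$. By \eqref{eq:ext} and Lemma \ref{lem:leaves},
\begin{equation}\label{eq:upper}
|\Delta_Q|\,\|g_Q\|_p^p\leq|\Delta_Q|\,\mu(Q)^{-\beta}\leq2R^{-1/n}.
\end{equation}
We will find $Q\in\cQ$ for which the left side is bounded below by a positive constant depending only on $d$.

\subsection{Maximal functions}

We use a maximal function of the type introduced by Peetre \cite{Peetre}:
$$M_Q(x)=\sup_{z\in\R^d}|g_Q(x+z)|(1+\|z\|_Q)^{-\eps}.$$
It is positive and continuous, and the supremum is attained.

\begin{lemma}\label{lem:max}
Let $Q\in\cQ$ and $x\in G$.
\begin{enumerate}
\item[(i)] $M_Q(x+z)\leq(1+\|z\|_Q)^\eps M_Q(x)$. In particular, $\eps^{-1}\log M_Q$ is $1$-Lipschitz along orbits, for $\|\cdot\|_Q$.
\item[(ii)] The first and second derivatives of $v(z)=g_Q(x+z)e(-a_Q\cdot z)$ at $z$, along vectors with $\|\cdot\|_Q\leq1$, are $O(M_Q(x+z))$.
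\item[(iii)] $\|M_Q\|_p^p\ll p^d\|g_Q\|_p^p$.
\item[(iv)] If $|g_Q(x)|\geq M_Q(x)/2$, then
$$|g_Q(x)|^p\ll p^{d/2}|\Delta_Q|\int_{\|y\|_Q\leq p^{-1/2}}|g_Q(x+y)|^p\dd y.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the triangle inequality. In linear coordinates in which $\|\cdot\|_Q$ is comparable to the Euclidean norm, the frequencies of $v$ are $O(1)$. So $v$ is reproduced by convolution with a fixed Schwartz function, and (ii) follows.

For (iii), let $z$ attain the supremum defining $M_Q(x)$. By (i), $|g_Q(x+z)|\geq M_Q(x+z)$. By (ii), $|g_Q(x+y)|\geq(1-O(1/p))|g_Q(x+z)|$ whenever $\|y-z\|_Q\leq1/p$. Hence
$$M_Q(x)^p\ll p^d|\Delta_Q|\int_{\R^d}|g_Q(x+y)|^p(1+\|y\|_Q)^{-\eps p}\dd y.$$
Now integrate in $x$, noting that $\eps p>d+1$.

In (iv), parts (i) and (ii) show that $\log|v|$ has bounded second derivatives on the ball $\|y\|_Q\leq p^{-1/2}$. For $y$ in this ball it follows that $|v(y)v(-y)|\geq e^{-O(1/p)}|v(0)|^2$. Thus $|v(y)|^p+|v(-y)|^p\gg|v(0)|^p$, and we integrate in $y$.
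\end{proof}

\subsection{Removing large amplitudes}

Let $\lambda_i=e^{\eps i}$ for $i\in\Z$, and decompose $g_Q=\sum_ig_{Q,i}$, where
$$g_{Q,i}=g_Q\cdot\max\big(0,\,1-|\eps^{-1}\log M_Q-i|\big).$$
When $F(x)\neq0$, define $i(x)$ by $\lambda_{i(x)}\leq|F(x)|<\lambda_{i(x)+1}$, and put
$$\psi_Q(x)=\frac1{F(x)}\sum_{i\leq i(x)+3}g_{Q,i}(x).$$
Put $\psi_Q(x)=0$ when $F(x)=0$. Thus $\psi_Q$ equals $g_Q/F$ times a number in $[0,1]$, and
\begin{equation}\label{eq:psi}
\psi_Q(x)\neq0\ \Longrightarrow\ M_Q(x)\leq e^{4\eps}|F(x)|.
\end{equation}
In particular $|\psi_Q|\leq e^{4\eps}$ everywhere.

\begin{lemma}\label{lem:trunc}
For every subfamily $\cF\subset\cQ$,
$$\sum_{Q\in\cF}\mu(Q)\big(1-\E\Real\psi_Q\big)\leq\frac1p.$$
\end{lemma}

\begin{proof}
Let $H_i=\sum_{Q\in\cF}\mu(Q)g_{Q,i}$. By \eqref{eq:EL}, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{t\geq4}\E\frac{|H_{i(x)+t}(x)|}{|F(x)|}\leq\frac1p.
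\end{equation}

By \eqref{eq:tree} and Lemma \ref{lem:max}(i),(ii), the functions $u_Q=\dens(Q)g_{Q,i}/(C_R\lambda_i)$ satisfy the hypotheses of Proposition \ref{prop:level} for a suitable $C_R$. We take $u_Q=0$ for leaves outside $\cF$. On $Y_Q$ we have $|\eps^{-1}\log M_Q-i|<2$. Integrating the level set estimate, we obtain with $b=r+1$ that
$$\int_G|H_i|^b\ll_R\lambda_i^bW_i,\qquad W_i:=\sum_{Q\in\cQ}|Q|\,|\Delta_Q|\meas\{|\eps^{-1}\log M_Q-i|<2\}.$$
By Lemma \ref{lem:max}(iii) and \eqref{eq:upper},
$$\sum_i\lambda_i^pW_i\leq4e^{2\eps p}\sum_{Q\in\cQ}|Q|\,|\Delta_Q|\,\|M_Q\|_p^p\ll p^de^{2\eps p}.$$
Therefore, for $t\geq4$ and $p\geq6b$,
$$\E\Big|\frac{H_{i(x)+t}(x)}{F(x)}\Big|^b\leq\sum_i\lambda_{i+1}^{p-b}\int_G|H_{i+t}|^b\ll_Rp^de^{2\eps p-\eps(t-1)(p-b)}\leq p^de^{-(t-3)\eps p/2}.$$
Since $\eps p=p^{1/4}$, taking $b$-th roots and summing over $t$ gives \eqref{eq:goal} for large $p$.
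\end{proof}

\subsection{Coherence and separation}

Say that $Q\in\cQ$ is \emph{coherent} at $x$ if $|\psi_Q(x)-1|\leq s$. In that case \eqref{eq:psi} gives
\begin{equation}\label{eq:coherent}
|g_Q(x)|\geq M_Q(x)/2,\qquad\arg g_Q(x)=\arg F(x)+O(s).
\end{equation}
Since $|\psi_Q-1|^2\leq e^{8\eps}-1+2(1-\Real\psi_Q)$, Lemma \ref{lem:trunc} and Markov's inequality give
\begin{equation}\label{eq:incoherent}
\sum_{Q\in\cQ}\mu(Q)\,\PP(Q\text{ is not coherent})\ll\eps s^{-2}.
\end{equation}

Call a cube $P$ of the tree \emph{bad} at $x$ if the leaves in $\cQ$ that are contained in $P$ and are not coherent at $x$ have total mass greater than $s|P|$. Let $\Omega_Q$ be the set of $x$ at which no cube $P\supset Q$ of the tree is bad. Taking $P=Q$ and using $\dens(Q)\geq R^{-1}>s$, we see that $Q$ is coherent on $\Omega_Q$.

For fixed $x$, the maximal bad cubes are disjoint. Their total volume is at most $s^{-1}$ times the mass of the leaves in $\cQ$ that are not coherent at $x$. By \eqref{eq:tree} and \eqref{eq:incoherent},
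\begin{equation}\label{eq:Omega}
\sum_{Q\in\cQ}\mu(Q)\,\PP(G\setminus\Omega_Q)\ll_R\eps s^{-3}=p^{-3/5}.
\end{equation}

Call a cube $P$ of the tree \emph{poor} if the leaves in $\cQ$ lying at least $k$ levels below $P$ have total mass less than $|P|/R$. Call $Q\in\cQ$ \emph{typical} if it does not lie $k$ or more levels below any poor cube. By considering the maximal poor cubes, we see that the leaves in $\cQ$ that are not typical have total mass at most $1/R$.

\begin{lemma}[Separation]\label{lem:sep}
Let $Q\in\cQ$ be typical. If $x$ and $x+z$ lie in $\Omega_Q$ and $\|z\|_Q\leq2p^{-1/2}$, then $|z|\leq1$.
\end{lemma}

\begin{proof}
Suppose that $|z|>1$. Fix a small $\gamma>0$, depending only on $R$ and $d$, such that $\|z\|_{P_0}>\gamma$ and such that $\|z\|_P\leq\gamma$ implies $\osc_P\Phi_z\leq1/4$. Let $P$ be the largest cube of the tree containing $Q$ with $\|z\|_P\leq\gamma$. Then $P\neq P_0$, so $\|z\|_P\asymp_R1$ by \eqref{eq:compare}. Since $p$ is large, \eqref{eq:compare} also shows that $Q$ lies at least $k$ levels below $P$. Hence $P$ is not poor.

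Let $\cF$ be the set of leaves in $\cQ$ that lie at least $k$ levels below $P$ and are coherent at both $x$ and $x+z$. As $P$ is bad at neither point,
\begin{equation}\label{eq:rich}
\sum_{Q'\in\cF}\mu(Q')\geq(R^{-1}-2s)|P|\geq\frac{|P|}{2R}.
\end{equation}
For $Q'\in\cF$ we have $\|z\|_{Q'}\ll_R2^{-k}$. Lemma \ref{lem:max}(ii) and \eqref{eq:coherent} therefore give
$$g_{Q'}(x+z)=e(a_{Q'}\cdot z)\,g_{Q'}(x)\big(1+O_R(2^{-k})\big).$$
Taking arguments and using \eqref{eq:coherent} again,
$$2\pi\,a_{Q'}\cdot z\equiv\arg F(x+z)-\arg F(x)+O_R(2^{-k}+s)\pmod{2\pi}.$$

The numbers $a_{Q'}\cdot z$ are values of $\Phi_z$ on $P$, so they lie in an interval of length $1/4$. It follows that they all lie within $O_R(2^{-k}+s)$ of one real number $t$.

Let $j=\lfloor k/3\rfloor$. By the choice of $k$ and $p$, this error is less than $c_R4^{-j}\|z\|_P$. Each $Q'\in\cF$ has a regular ancestor $j$ levels below $P$. By Lemma \ref{lem:sublevel} these ancestors have total volume $O(2^{-j}|P|)$, and hence total mass $O(R2^{-j}|P|)$. This contradicts \eqref{eq:rich} when $k$ is large in terms of $R$.
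\end{proof}

\subsection{Conclusion}

Apply Lemma \ref{lem:trunc} to the family of leaves with $\E\Real\psi_Q<1-20d/p$. It shows that this family has mass at most $1/(20d)$. By \eqref{eq:Omega}, the leaves with $\PP(G\setminus\Omega_Q)>p^{-1/2}$ have mass $O_R(p^{-1/10})$. The leaves that are not typical have mass at most $1/R$. Since $\cQ$ has mass at least $1/(5d)$, there is a typical $Q\in\cQ$ with
$$\E\Real\psi_Q\geq1-\frac{20d}p,\qquad\PP(G\setminus\Omega_Q)\leq p^{-1/2}.$$

Fix this $Q$, write $g=g_Q$, and choose a compact set $\Omega\subset\Omega_Q$ with $\PP(G\setminus\Omega)\leq2p^{-1/2}$. Since $|\psi_Q|\leq e^{4\eps}$ and $\eps p^{-1/2}\leq1/p$,
\begin{equation}\label{eq:lower}
\int_\Omega|F|^{p-1}|g|\geq\E\big[1_\Omega\Real\psi_Q\big]\geq1-\frac{20d}p-e^{4\eps}\PP(G\setminus\Omega)\geq\Big(1-\frac Cp\Big)\PP(\Omega).
\end{equation}

Define $g^*(x)=\sup_{|z|\leq1}(1_\Omega|g|)(x+z)$. We claim that
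\begin{equation}\label{eq:star}
\|g^*\|_p^p\ll p^{d/2}|\Delta_Q|\,\|g\|_p^p.
\end{equation}
Let $U(x)$ be the set of $y\in\R^d$ such that $\|y-z\|_Q\leq p^{-1/2}$ for some $z$ with $|z|\leq1$ and $x+z\in\Omega$. By \eqref{eq:coherent} and Lemma \ref{lem:max}(iv),
$$g^*(x)^p\ll p^{d/2}|\Delta_Q|\int_{U(x)}|g(x+y)|^p\dd y.$$
Integrating over $x$ and translating gives
$$\|g^*\|_p^p\ll p^{d/2}|\Delta_Q|\int_G|g(x)|^p\vol\{y:y\in U(x-y)\}\dd x.$$
If $y\in U(x-y)$, then $y$ is within Euclidean distance $1$ of the set
$$\{w\in\R^d:\|w\|_Q\leq p^{-1/2},\ x-w\in\Omega\}.$$
By Lemma \ref{lem:sep}, this set has Euclidean diameter at most $1$. The volume in the last integral is therefore $O(1)$, which proves \eqref{eq:star}.

Finally, by translation invariance, H\"older's inequality, Lemma \ref{lem:peaks} and \eqref{eq:star},
$$\int_\Omega|F|^{p-1}|g|\leq\int_G\cA(1_\Omega|F|^{p-1})\,g^*\leq\PP(\Omega)^{1-2/p}\big(C|\Delta_Q|\,\|g\|_p^p\big)^{1/p}.$$
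Here the factors $p^{-d/2}$ and $p^{d/2}$ have cancelled. Compare this with \eqref{eq:lower} and raise to the power $p$. Since $\PP(\Omega)\geq1/2$, we obtain
$$|\Delta_Q|\,\|g_Q\|_p^p\geq c,$$
where $c>0$ depends only on $d$. For large $R$ this contradicts \eqref{eq:upper}. Thus $f$ is supported on a hyperplane, and Proposition \ref{prop:main} is proved. \qed

\end{document}
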